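\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[hmargin=2.7cm,vmargin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\ol}{\overline}
\newcommand{\dLH}{d_{\mathrm{LH}}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mod}{Mod}
\renewcommand{\labelenumi}{(\roman{enumi})}

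\begin{document}

\title{Universality of the Lagrangian Hofer geometry of Clifford tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Hamiltonian orbit of the monotone fiber of any closed monotone toric manifold, equipped with the Lagrangian Hofer metric, contains a quasi-isometric copy of every separable metric space. This covers the Clifford tori in $\C P^n$ and $S^2\times S^2$, as well as the equator in $S^2$. In dimension four and higher, the orbit contains an isometric copy of $C^\infty_c((0,1))$ with the uniform norm.
\end{abstract}

\section{Main result}

Let $(M,\omega)$ be a closed connected symplectic manifold. We write $\phi_H^t$ for the flow of a Hamiltonian $H$, $\phi_H$ for its time-one map, and $\osc=\max-\min$. Hofer's norm \cite{Hof}
$$\|\phi\|=\inf_{\phi_H=\phi}\int_0^1\osc H_t\,dt$$
is invariant under conjugation, so that $\|\phi^{-1}\psi\|$ is a biinvariant metric on $\Ham(M,\omega)$. Chekanov \cite{Che} carried it over to the orbit $\cL(L)=\{\phi(L)\,|\,\phi\in\Ham(M,\omega)\}$ of a closed connected Lagrangian $L$ by setting
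$$\dLH(L',L'')=\inf\{\|\phi\|\,|\,\phi(L')=L''\}\,,$$
and proved that this is again a metric.

The large-scale geometry of these orbits is less understood than that of the group, especially when $L$ is positively monotone. For the Clifford torus $T$ in $S^2\times S^2$ or in $\C P^n$, $n\geq2$, Zapolsky \cite{Zap25} found a family $(L_t)_{t\in\R}\subset\cL(T)$ with
$$\tfrac12|s-t|-D\leq\dLH(L_s,L_t)\leq|s-t|\,.$$
Recently Polterovich and Shelukhin \cite{PS26} settled the long-standing case $n=1$, by finding a quasi-isometric line in the space of equators of $S^2$.

Each of these Lagrangians is the monotone fiber of the moment map of a toric manifold. We show that the orbit of every such fiber is coarsely as large as it can be. Let $V=C^\infty_c((0,1))$, with the uniform norm $\|\cdot\|_\infty$.

\begin{thm}\label{thm:main}
Let $(M,\omega)$ be a closed connected monotone toric manifold of dimension $2n$, and let $T\subset M$ be its monotone fiber. There is a family $(L_h)_{h\in V}\subset\cL(T)$ with the following properties.
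\begin{enumerate}
\item If $n\geq2$, then for all $h,h'\in V$
$$\dLH(L_h,L_{h'})=\|h-h'\|_\infty\,.$$
\item If $n=1$, so that $T$ is an equator in $S^2$, there is $C>0$ such that for all $h,h'\in V$
$$C^{-1}\|h-h'\|_\infty-C\leq\dLH(L_h,L_{h'})\leq C\|h-h'\|_\infty+C\,.$$
\end{enumerate}
\end{thm}

\noindent The space $V$ contains $(\R^k,\|\cdot\|_\infty)$ for each $k$. Its completion contains $C([0,1])$, and hence, by the Banach--Mazur theorem, every separable metric space. This gives:

\begin{coroll}
Every separable metric space embeds quasi-isometrically into $\cL(T)$. If $n\geq2$, the multiplicative constant can be taken to be $1$ and the additive one arbitrarily small, and every finite metric space embeds isometrically. \qed
\end{coroll}

\noindent Since $\cL(T)$ is itself separable, up to quasi-isometry no other metric space embeds into it. We do not know whether the embedding in (ii) can be made isometric.

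Earlier unboundedness results for $\dLH$, some with infinite-dimensional quasi-flats, concern for instance open manifolds and stabilized Lagrangians \cite{Kha,Ush,Sey}. In the Hamiltonian group, infinite-dimensional quasi-flats come from \cite{FOOO19} for $S^2\times S^2$, from \cite{PS23} for $S^2$, and from the recent work of Jo and Kang \cite{JK} for $\C P^n$. Such flats may collapse in $\cL(T)$: on $S^2$ every autonomous flow moves the equator only a bounded distance, see \cite{ST,PS26}. As far as we know, Theorem \ref{thm:main} is new for each $M$.

The proof of (i) follows the scheme of \cite{Kha,Zap25}, which compares spectral invariants that agree on the stabilizer of $T$. That spectral invariants of $\C P^n$ depend on the characteristic was discovered in \cite{KS}. We obtain a continuum of invariants by mixing the action filtration with a $p$-adic valuation, which plays the role that bulk deformations play in \cite{FOOO12,FOOO19}. The proof of (ii) rests on a one-sided form of the Strip Lemma of \cite{PS26}, combined with the link quasi-morphisms of \cite{CHMSS}.

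\section{Proof}

\subsection{Two estimates}

Hamiltonians are $1$-periodic in time, and $\ol H_t=-H_{1-t}$. The path $\phi_H^t\phi_G^t$ is generated by $H_t+G_t\circ(\phi_H^t)^{-1}$. Together with the conjugation invariance of the norm, this gives:
\begin{itemize}
\item[$(*)$] If $H$ is autonomous and $\|\theta\|<d$, then $\theta\phi_H=\phi_F$ for some $F$ with $\int_0^1\osc(F_t-H)\,dt<d$.
\end{itemize}
The two parts of the theorem come from the following two propositions.

\begin{prop}\label{prop:toric}
Let $n\geq2$. There exist a Lagrangian torus in $M$ with a Weinstein neighborhood $\mathbb T^n\times\mathcal U$, where $0\in\mathcal U\subset\R^n$, a vector $\xi\neq0$, and $s_0>0$ with $[0,s_0]\xi\subset\mathcal U$, as well as functions $c_s\colon C^\infty(M\times S^1)\to\R$ and constants $C_s$ for $s\in(0,s_0)$, such that:
\begin{itemize}
\item $c_s(H)-c_s(H')\leq\int_0^1\max(H_t-H'_t)\,dt$;
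\item $|c_s(H)-a|\leq C_s$ whenever $H\equiv a$ on $K_s:=\mathbb T^n\times\{s\xi\}$;
\item $|c_s(F)-c_{s'}(F)|\leq C_s+C_{s'}$ whenever $\phi_F(T)=T$.
\end{itemize}
\end{prop}

For $n=1$ we scale $S^2$ to have area $1$. Let $r\colon S^2\to[0,1]$ be the height function generating the $1$-periodic rotation, so that $T=\{r=\frac12\}$.

\begin{prop}\label{prop:sphere}
There exist an open interval $I\subset(0,\frac12)$, a map $w\in\Ham(S^2)$, and $C>0$ with the following property. Let $h\in C_c^\infty(I)$ satisfy $\max h=\|h\|_\infty$, and let $R,R'\geq0$ be integers with $\max(R,R')\geq\frac12\|h\|_\infty$. If $\phi_F(w^R(T))=w^{R'}(T)$, then
$$\|h\|_\infty\leq C\Big(1+\int_0^1\osc(F_t-h\circ r)\,dt\Big)\,.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Pick a linear function $\sigma$ on $\R^n$ with $\sigma(\xi)=1$, and $\chi\in C_c^\infty(\mathcal U,[0,1])$ equal to $1$ on $[0,s_0]\xi$. For $h\in C_c^\infty((0,s_0))$ let $H_h=\chi\cdot(h\circ\sigma)$, viewed as a function on $M$. These functions Poisson commute and depend linearly on $h$. Moreover $H_h\equiv h(s)$ on $K_s$, and $\osc H_h=\osc h$.

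Fix $h$, put $H=H_h$, and choose $s,s'$ with $h(s)-h(s')=\osc h$. Let $k\geq1$, and suppose that $\theta\phi_{kH}(T)=T$ and $\|\theta\|<d$. Taking $F$ as in $(*)$, we get from Proposition \ref{prop:toric}
$$k\osc h-C_s-C_{s'}\leq c_s(kH)-c_{s'}(kH)\leq c_s(F)-c_{s'}(F)+d\leq C_s+C_{s'}+d\,.$$
By the invariance of $\dLH$ and the triangle inequality, it follows that
$$k\osc h-2(C_s+C_{s'})\leq\dLH(T,\phi_H^k(T))\leq k\,\dLH(T,\phi_H(T))\leq k\osc h\,.$$
Letting $k\to\infty$ gives $\dLH(T,\phi_H(T))=\osc h$. Since the flows commute,
$$\dLH(\phi_{H_h}(T),\phi_{H_{h'}}(T))=\osc(h-h')\,.$$
Finally, $V$ embeds linearly and isometrically into $(C_c^\infty((0,s_0)),\osc)$: place rescaled copies of $h/2$ and $-h/2$ on two disjoint subintervals.

(ii) Identify $V$ with $C_c^\infty(I)$ and put
$$a_h=\phi_{h\circ r}\,,\qquad R(h)=\lceil\|h\|_\infty\rceil\,,\qquad L_h=a_hw^{R(h)}(T)\,.$$
Let $t=\|h-h'\|_\infty$. Biinvariance gives $\dLH(L_h,L_{h'})\leq2t+(t+1)\|w\|$. For the lower bound we may assume $t=\max(h-h')$, exchanging $h$ and $h'$ if necessary. Note that $\max(R(h),R(h'))\geq t/2$. If $\theta(L_h)=L_{h'}$, then $(a_{h'}^{-1}\theta a_{h'})a_{h-h'}$ maps $w^{R(h)}(T)$ to $w^{R(h')}(T)$. Hence $t\leq C(1+\|\theta\|)$ by $(*)$ and Proposition \ref{prop:sphere}.
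\end{proof}

\subsection{Hamiltonian spectral invariants}

Until the end of Section \ref{ss:toric} we assume $n\geq2$ and scale $\omega$ so that $[\omega]=c_1(M)$. The symbol $C_s$ denotes a constant which never depends on a Hamiltonian, and which may change from line to line.

Let $\K$ be a finite extension of $\Q_p$, with valuation $\val$ and ring of integers $\cO$. As an abstract field $\K$ embeds into $\C$, so algebraic facts established over $\C$ apply to it. Fix a homomorphism $b\colon H_2(M;\Z)\to\cO^\times$. Let $QH(M;b)$ be $H_*(M;\K)$, with the quantum product $*$ in which spheres of class $A$ have weight $b(A)$. By monotonicity all sums are finite, and we use no quantum variable.

For nondegenerate $H$, let $CF(H)$ be the Floer complex \cite{MS} with coefficients changed from $\Z[H_2(M)]$ to $\K$ by means of $b$. Thus $CF(H)$ is the finite-dimensional space spanned by the $1$-periodic orbits $x$. We choose a capping $\hat x$ of each orbit, and weigh a curve by the value of $b$ on the sphere obtained by capping its ends. The PSS map identifies the homology of $CF(H)$ with $QH(M;b)$.

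Let $\cA_H(\hat x)=\int H_t(x(t))\,dt-\int\hat x^*\omega$ be the action. Let $\ind$ be the Conley--Zehnder index, normalized to equal the Morse index for small Morse functions. The number
$$\sa(x)=\cA_H(\hat x)-\tfrac12\ind(\hat x)$$
does not depend on the capping. For $s>0$ and $a\in QH(M;b)$ define
$$\ell_s\Big(\sum_xz_xx\Big)=\max_x\big(\sa(x)-s\val(z_x)\big)\,,\qquad c_s(a,H)=\inf\{\ell_s(z)\,|\,\partial z=0,\ [z]=a\}\,.$$
A map defined by counting curves has matrix entries in $\cO$. So if it raises the action by at most $\delta$ and lowers the index by at most $j$, it raises $\ell_s$ by at most $\delta+j/2$. We obtain the following properties.
\begin{itemize}
\item \textbf{(finiteness):} $c_s(a,H)\in\R$ for $a\neq0$, because the boundaries form a closed subspace.
\item \textbf{(continuity):} $c_s(a,H)-c_s(a,H')\leq\int_0^1\max(H_t-H_t')\,dt$, by the usual estimate for continuation maps. In particular $c_s(a,\cdot)$ is independent of auxiliary choices and extends to all Hamiltonians.
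\item \textbf{(module inequality):} for fixed $a$, we have $c_s(a*a',H)\leq c_s(a',H)+C_s$ for all $a'$. Indeed, $a$ is a linear combination of integral classes. Multiplication by such a class counts Floer cylinders passing through a cycle, and these lower the index by at most $2n$ without raising the action.
\item \textbf{(duality):} if $H$ is nondegenerate and $a\neq0$, there is $a'$ with intersection pairing $\langle a,a'\rangle=1$ and $c_s(a',\ol H)\leq-c_s(a,H)$.
\end{itemize}
To prove duality, recall that $CF(\ol H)$ is the dual complex of $CF(H)$, and that the induced pairing on homology is the intersection pairing \cite{EP}. The dual basis consists of the reversed orbits $\ol x$, and $\sa(\ol x)=-\sa(x)-n$. Now $\exp\ell_s$ is a non-Archimedean norm relative to the absolute value $\exp(-s\val)$, and the norm on $CF(\ol H)$ is at most the dual of the norm on $CF(H)$. A cycle $z$ representing $a$ lies at distance $\exp c_s(a,H)$ from the boundaries. The Hahn--Banach theorem holds over $\K$ \cite{Ing}. It provides a functional of norm $\exp(-c_s(a,H))$ which kills the boundaries and equals $1$ on $z$. Its class is $a'$.

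The next lemma adapts an argument of Entov and Polterovich \cite{EP}.

\begin{lemma}\label{lem:EP}
Let $e\neq0$ be an idempotent with $e*QH(M;b)=\K e$. Then $c_s(e,H)+c_s(e,\ol H)\leq C_s$ for all $H$.
\end{lemma}
\begin{proof}
We may assume that $H$ is nondegenerate. Apply duality to $a=e$, and write $e*a'=\alpha e$. Then $1=\langle e*e,a'\rangle=\langle e,e*a'\rangle=\alpha\langle e,e\rangle$, and so $e=(\langle e,e\rangle e)*a'$. The module inequality gives $c_s(e,\ol H)\leq c_s(a',\ol H)+C_s\leq-c_s(e,H)+C_s$.
\end{proof}

\subsection{Lagrangian quantum homology}

Let $L\subset M$ be a monotone Lagrangian torus with a spin structure, so that $\omega=\frac12\sm$ on $H_2(M,L)$, where $\sm$ is the Maslov index. Let $\rho\colon H_2(M,L;\Z)\to\K^\times$ be a homomorphism extending $b$. The pearl complex $C(L;\rho)$ is spanned over $\K$ by the critical points of a Morse function on $L$, and a trajectory of total class $\beta$ has weight $\rho(\beta)$. Its homology has a unit $[L]$ and is a module over $QH(M;b)$, with action denoted by $\bullet$; see \cite{BC07,BC12,Zap15}.

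For $\sm(\beta)=2$, let $n_\beta$ be the signed number of holomorphic disks of class $\beta$ through a generic point of $L$. We use two standard facts \cite{BC12,Aur}.
\begin{itemize}
\item \textbf{(nonvanishing):} if $\sum_\beta n_\beta\rho(\beta)\,\partial\beta=0$ in $H_1(L;\K)$, then $[L]\neq0$.
\item \textbf{(divisor axiom):} if $D$ is a smooth divisor disjoint from $L$, then
$$[D]\bullet[L]=\sum_\beta n_\beta\rho(\beta)(D\cdot\beta)\,[L]\,.$$
\end{itemize}

Fix $e$ as in Lemma \ref{lem:EP}, and call $(L,\rho)$ \emph{adapted} if $e\bullet[L]=[L]\neq0$. Since the boundaries form a closed subspace, there is then a constant $C_\rho$ such that
\begin{equation}\label{eq:coeff}
\text{every pearl cycle representing $[L]$ has a coefficient of valuation at most $C_\rho$.}
\end{equation}
We first treat the case in which $\rho$ takes unit values. This is a valued analog of the boundedness lemma in \cite{Zap25}.

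\begin{lemma}\label{lem:stab}
Let $(L,\rho)$ be adapted, with $\rho$ taking values in $\cO^\times$. For each $F$ with $\phi_F(L)=L$ there is $A(F)\in\R$ such that $|c_s(e,F)-A(F)|\leq C_s$ for all $s>0$.
\end{lemma}
\begin{proof}
The paths $t\mapsto\phi_F^t(y)$, $y\in L$, form a connected family of chords of $L$. They can be capped because $M$ is simply connected. Let $A(F)$ be the action of such a capped chord minus half its Robbin--Salamon index. By monotonicity this is independent of the capping. It is locally constant in $y$, hence constant. Reversing time gives $A(\ol F)=-A(F)$.

Let $F'$ be a $C^2$-small perturbation of $F$ whose orbits and chords are nondegenerate. Define $\sa(\gamma)$ for a chord $\gamma$ of $F'$ as action minus half the index. Each such chord is close to a chord of $F$, so $|\sa(\gamma)-A(F)|\leq n$. Consider the closed-open map and the Lagrangian PSS map,
$$CF(F')\to CF(L;F')\to C(L;\rho)\,.$$
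Their composition induces $a\mapsto a\bullet[L]$. The first map lowers the index by $n$, and raises the action by at most an arbitrarily small amount \cite{Alb08,Zap15,LZ}. Both maps have entries in $\cO$.

Let $z$ be a cycle representing $e$. By \eqref{eq:coeff}, its image in $CF(L;F')$ has a coefficient of valuation at most $C_\rho$, at some chord $\gamma$. Hence some orbit $x$ has $\val(z_x)\leq C_\rho$ and $\sa(x)\geq\sa(\gamma)-n$. Thus $\ell_s(z)\geq A(F)-2n-sC_\rho$. Letting $F'\to F$, we get $c_s(e,F)\geq A(F)-C_s$. The same inequality for $\ol F$, combined with Lemma \ref{lem:EP}, gives the upper bound.
\end{proof}

Now let $(K,\rho)$ be an arbitrary adapted pair. Since $\val\circ\rho$ vanishes on $H_2(M)$, there is $\xi\in H^1(K;\R)$ with $\val\rho(\beta)=\xi(\partial\beta)$. Take a Weinstein neighborhood $\mathbb T^n\times\mathcal U$ of $K$, with $\mathcal U\subset H^1(K;\R)$, and put $K_s=\mathbb T^n\times\{s\xi\}$. We choose the signs so that
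\begin{equation}\label{eq:flux}
\omega(\beta)=\tfrac12\sm(\beta)+s\val\rho(\beta)\qquad\text{for }\beta\in H_2(M,K_s)\cong H_2(M,K)\,.
\end{equation}
The invariant $c_s$ detects $K_s$ rather than $K$:

\begin{lemma}\label{lem:control}
There is $s_0>0$ such that for all $s\in(0,s_0)$ and all $H$,
$$c_s(e,H)\geq\int_0^1\min_{K_s}H_t\,dt-C_s\,.$$
\end{lemma}
\begin{proof}
The torus $K_s$ need not be monotone, so we use Fukaya's trick \cite{Fuk}. Fix generic pearl data for $K$, with almost complex structure $J$. Choose diffeomorphisms $\varphi_s$ of $M$ with $\varphi_s(K)=K_s$ and $\varphi_s\to\mathrm{id}$ in $C^1$ as $s\to0$. For small $s$, the structures $J_s=(\varphi_s)_*J$ are uniformly tamed by $\omega$. Pushing all the data forward by $\varphi_s$ gives a pearl complex and a module action for $K_s$ which are identical to those of $K$.

Let $H$ be generic. Define $\Phi\colon CF(H)\to C(K_s;\rho)$ by counting rigid configurations with two parts. The first is a solution $u\colon(-\infty,0]\times S^1\to M$ of Floer's equation for $H$, asymptotic to an orbit $x$, with boundary on $K_s$. The second is a pearl trajectory from $u(0,0)$ to a critical point $y$. The weight is $\rho(\beta)$, where $\beta$ is the total class, including the capping $\hat x$. The almost complex structure for $u$ is generic, close to $J_s$, and equal to $J_s$ along the boundary.

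For a monotone Lagrangian this is the usual closed-open map, compare \cite{Alb05,BC07,FOOO19}. It is a chain map. Gluing in a PSS cap and then switching off the Hamiltonian shows that it induces $a\mapsto a\bullet[K]$. These arguments use monotonicity for two purposes, to control bubbling and to bound the energy in terms of the index. We check both for $K_s$.

The bubbles are spheres in the monotone manifold $M$ and $J_s$-holomorphic disks on $K_s$. The latter are exactly the images under $\varphi_s$ of the $J$-holomorphic disks on $K$. They have the same Maslov indices, all at least $2$, and the same transversality and compactness properties. So the analysis of bubbles and pearls is unchanged.

Next, let $u$ be any of the Hamiltonian-perturbed curves in these arguments, and let $E(u)$ be its energy. Its domain has a boundary collar $[-1,0]\times S^1$, with coordinates $(\sigma,t)$, on which $|\partial_tu|\leq\mathrm{const}\cdot|\partial_\sigma u|+C_H$. Here $C_H$ denotes constants which may depend on $H$. Fix a $1$-form $\vartheta$ on $M$ which near $K$ is closed and represents $\xi$. Apply Stokes' theorem on $[\sigma,0]\times S^1$ and average over $\sigma\in[-1,0]$. This gives
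$$|\xi(\partial u)|\leq\mathrm{const}\int_{[-1,0]\times S^1}|\partial_tu|\,(1+|\partial_\sigma u|)\leq C_0E(u)+C_H\,,$$
with $C_0$ independent of $H$ and $s$. Let $\beta_u$ be the class of $u$, with its end capped if it has one. By the energy identity and \eqref{eq:flux},
$$E(u)\leq\omega(\beta_u)+C_H\leq\tfrac12\sm(\beta_u)+sC_0E(u)+C_H\,.$$
So for $s<1/(2C_0)$ the energy is bounded in terms of the index. Hence all counts are finite, and $\Phi$ has the properties stated above.

Consider now a configuration counted by $\Phi$, and put $m=\int_0^1\min_{K_s}H_t\,dt$. The energy of $u$ and the areas of the pearls are nonnegative, so $\cA_H(\hat x)+\omega(\beta)\geq m$. Rigidity means that $\ind(\hat x)+\sm(\beta)=n+\ind(y)$, which is at most $2n$. By \eqref{eq:flux},
$$s\val\rho(\beta)\geq m-\sa(x)-n\,.$$
Therefore every coefficient of $\Phi(z)$ has valuation at least $(m-\ell_s(z)-n)/s$. If $z$ represents $e$, then $\Phi(z)$ represents $[K]$, and \eqref{eq:coeff} yields $\ell_s(z)\geq m-n-sC_\rho$. The case of general $H$ follows by continuity.
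\end{proof}

\subsection{The Chekanov torus}

We need an adapted pair with $\xi\neq0$. The torus will be a Chekanov torus \cite{CS,Bre} based at a well-chosen vertex of the moment polytope
$$P=\{y\in\R^n\,|\,\langle y,v_k\rangle\geq-1\,,\ k=1,\dots,N\}\,.$$
The fiber $T$ lies over $0$. Give $M$ an invariant K\"ahler structure, and let $D_1,\dots,D_N$ be the toric divisors.

Since $0\in P$, some vertex $y_*$ satisfies $\langle y_*,\sum_kv_k\rangle\geq0$. Choose coordinates in which the normals at $y_*$ are the standard basis $v_1,\dots,v_n$, so that $y_*=(-1,\dots,-1)$. In this and the next subsection, $1\leq i\leq n<j\leq N$. The integers $d_j=\langle y_*,v_j\rangle=-\sum_iv_{ji}$ satisfy
\begin{equation}\label{eq:dj}
d_j\geq0\,,\qquad\sum_jd_j\geq n\geq2\,.
\end{equation}

Let $x_1,\dots,x_n$ be the coordinates on the chart $\C^n$ at $y_*$, let $f=x_1\cdots x_n$, and let $S\cong\mathbb T^{n-1}$ be the subtorus preserving $f$. Let $Z\subset(\C^*)^n$ be the preimage of the segment $\{(t,\dots,t)\,|\,-1<t<1/\max d_j\}\subset P$. It lies in the zero level of the moment map of $S$. Up to a positive factor, $(\log|x_i|)_i$ is the gradient of the strictly convex symplectic potential, so $|f|$ increases from $0$ to $\infty$ along the segment. Hence $Z$ is given by equations $|x_i|=r_i(|f|)$, and $f$ identifies $Z/S$ with $\C^*$.

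The reduced area of $\C^*$ is $1+1/\max d_j>1$. Choose a smooth closed disk $B\subset\C^*$ of area $1$ and an interior point $\epsilon$ of $B$. Let
$$K=Z\cap f^{-1}(\partial B)\,,\qquad D_0=\text{the closure of }\{f=\epsilon\}\,.$$
Then $K$ is a Lagrangian torus disjoint from $D_0,\dots,D_N$, and
\begin{equation}\label{eq:div}
\dv x_i=D_i+\sum_jv_{ji}D_j\,,\quad\dv f=\sum_iD_i-\sum_jd_jD_j\,,\quad\dv(f-\epsilon)=D_0-\sum_jd_jD_j\,.
\end{equation}
Frame $K$ by generators $Y_1,\dots,Y_{n-1}$ of $S$ and a lift of the tangent field of $\partial B$, and use the resulting spin structure.

The potential of such tori is known \cite{Aur,PT}. We also need the relative classes of the disks, so we compute them, following Auroux's method.

\begin{lemma}\label{lem:disks}
The torus $K$ is monotone. The holomorphic disks of Maslov index $2$ through a given point of $K$ are the following:
\begin{itemize}
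\item one disk meeting $D_0$ once;
\item for each $j$ and each decomposition $d_j=k_1+\dots+k_n$ with $k_i\geq0$, exactly $d_j!/(k_1!\cdots k_n!)$ disks meeting $D_j$ once and each $D_i$ exactly $k_i$ times.
\end{itemize}
They meet none of the remaining divisors $D_k$. All of them are regular and count positively.
\end{lemma}
\begin{proof}
By \eqref{eq:div}, the meromorphic volume form
$$\Omega=\frac{dx_1\wedge\dots\wedge dx_n}{f-\epsilon}$$
has divisor $-D_0-\sum_jD_j$. For every vector $Y$ we have
\begin{equation}\label{eq:Omega}
\Omega(Y_1,\dots,Y_{n-1},Y)=\mathrm{const}\cdot\frac{df(Y)}{f-\epsilon}\,,
\end{equation}
with a nonzero constant. So the phase of $\Omega$ on $K$ is null-homotopic, and $\sm(\beta)=2\beta\cdot(D_0+\sum_jD_j)$.

A lift of $B$ to $Z$ has area $1$ and Maslov index $2$. Join $K$ to $0\in\C^n$ by a path in $Z\setminus D_0$. Sweeping this path by a circle subgroup of $S$ gives a disk with area $0$ and Maslov index $0$. These classes and $H_2(M)$ generate $H_2(M,K)$, so $K$ is monotone.

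Let $u\colon(\D,\partial\D)\to(M,K)$ be holomorphic of Maslov index $2$. It meets exactly one of the divisors $D_0,D_j$, once and transversely. Parametrize $u$ so that this happens at $\zeta=0$ and so that $u(1)$ is the given point. The meromorphic function $g=f\circ u$ maps $\partial\D$ to $\partial B$, and \eqref{eq:div} gives the divisor of $g-\epsilon$. There are three cases.
\begin{itemize}
\item If $u$ meets $D_0$, then $g$ is the Riemann map onto $B$ with $g(0)=\epsilon$ and the prescribed value at $1$.
\item If $u$ meets $D_j$ and $d_j=0$, then $g$ is constant.
\item If $u$ meets $D_j$ and $d_j>0$, then $g(\zeta)=\psi(\zeta^{d_j})$. Here $\psi$ is the Riemann map onto the closure of $\C P^1\setminus B$, with $\psi(0)=\infty$ and the prescribed value at $1$. Thus $g$ has $d_j$ simple zeros.
\end{itemize}
By \eqref{eq:div}, each zero of $g$ is a zero of exactly one of the functions $x_i\circ u$. The order of $x_i\circ u$ at $0$ is $0$ in the first case and $v_{ji}$ in the others, and there are no further zeros or poles.

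Conversely, assign each zero of $g$ to some index $i$. There is a unique meromorphic function $x_i\circ u$ with the resulting divisor, with boundary modulus $r_i(|g|)$, and with the prescribed value at $1$. By the same uniqueness, the product of these functions is $g$. They therefore define a disk with boundary on $K$. In the last two cases it extends across $0$ and meets $D_j$ transversely there, since its vector of orders is $v_j$. Counting the assignments gives the stated list.

It remains to check regularity and signs. If $g$ is nonconstant, let $Y_n=\sqrt{-1}\,\zeta u'(\zeta)$. If $g$ is constant, then $u(\partial\D)$ lies in an $S$-orbit. In this case let $Y_n$ be a generator of the $(\C^*)^n$-action which, along this orbit, is tangent to $K$ and transverse to the orbit. In either case $Y_1,\dots,Y_n$ are holomorphic sections of $u^*TM$. They are tangent to $K$ along $\partial\D$, and tangent to the divisor at $0$.

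By \eqref{eq:Omega}, $\Omega(Y_1,\dots,Y_n)$ is a nonzero constant or a nonzero multiple of $\zeta g'/(g-\epsilon)$, so it has no zeros or poles. Hence $Y_1\wedge\dots\wedge Y_n$ has a simple zero at $0$ and no other zeros. We obtain an exact sequence of sheaves of holomorphic sections
$$0\to(\C^n,\R^n)\to(u^*TM,u^*TK)\to\C_0\to0\,,$$
where $\C_0$ is the normal line to the divisor, placed at $0$. Therefore $u$ is regular, and the kernel of the linearized operator is $\R^n\oplus\C_0$. The infinitesimal automorphisms of $(\D,1)$ account for $\C_0$, and evaluation at $1$ maps $\R^n$ isomorphically onto $T_{u(1)}K$.

After replacing $Y_n$ by $-Y_n$ if necessary, the boundary framing $(Y_1,\dots,Y_n)$ is homotopic to the framing of $K$. The sign of $u$ compares the orientation of the kernel induced by this framing with that of $\R^n\oplus\C_0$. Framed bundle pairs of this type form a connected family, parametrized by the line $\ker(\C^n\to T_{u(0)}M)\in\C P^{n-1}$. So the sign is the same for all of them. The family contains the pairs of the basic disks on $T$, framed by the torus action, and these count positively \cite{Cho,CO}.
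\end{proof}

\subsection{Proof of Proposition \ref{prop:toric}}\label{ss:toric}

We first choose the coefficients. On the lattice $\{\lambda\in\Z^N\,|\,\sum_k\lambda_kv_k=0\}$, the $\lambda_j$ are free coordinates. Consider the linear form
$$\kappa=\sum_i\lambda_i=\sum_jd_j\lambda_j\,.$$

\begin{lemma}
There are a prime $p$, a finite extension $\K$ of $\Q_p$, and $\lambda_1,\dots,\lambda_N\in\cO^\times$ such that
$$\sum_k\lambda_kv_k=0\,,\qquad0<\val\kappa<\infty\,,\qquad\det\sum_k\lambda_kv_kv_k^{\mathsf T}\neq0\,.$$
\end{lemma}
\begin{proof}
Each $\lambda_k$ is a primitive form on the lattice, since it is one of the free coordinates associated with a vertex off the $k$-th facet. Since $P$ is bounded, the lattice has a point at which all $\lambda_k$ are positive. Evaluating there shows that the determinant is a nonzero polynomial, and that $\kappa$ differs from $0$, from each $-\lambda_k$, and from each $\lambda_i$. By \eqref{eq:dj} it also differs from each $\lambda_j$.

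If the form $\kappa$ is divisible by a prime, let $p$ be that prime. Otherwise $\kappa$ is primitive, hence proportional to no $\lambda_k$, and we take $p$ so large that this remains true modulo $p$. In both cases no $\lambda_k$ vanishes identically on $\{\kappa=0\}$ over $\ol\F_p$. So over some finite field there is a point with $\kappa=0$ and all $\lambda_k\neq0$. Take $\K$ with this residue field. The lifts of the point to $\cO$ are Zariski dense, so at one of them neither $\kappa$ nor the determinant vanishes.
\end{proof}

\noindent For $\C P^n$ one can take all $\lambda_k=1$. Then $\kappa=n$, and $p$ is any prime dividing $n$.

\begin{proof}[Proof of Proposition \ref{prop:toric}]
Define homomorphisms on $H_2(M,T)$ and $H_2(M,K)$ by
$$\rho_T(\beta)=\prod_{k=1}^N\lambda_k^{D_k\cdot\beta}\,,\qquad\rho_K(\beta)=\kappa^{(D_0-\sum_iD_i)\cdot\beta}\prod_{k=1}^N\lambda_k^{D_k\cdot\beta}\,.$$
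By \eqref{eq:div} they have the same restriction $b$ to $H_2(M)$, and $b$ takes values in $\cO^\times$.

By the Batyrev--Givental presentation, see \cite{OT}, the algebra $QH(M;b)$ is generated by $[D_1],\dots,[D_N]$, and $[D_k]\mapsto\lambda_kz^{v_k}$ identifies it with the Jacobian ring of the Laurent polynomial $\sum_k\lambda_kz^{v_k}$. By the choice of $\lambda$, the point $z=(1,\dots,1)$ is a nondegenerate critical point. It gives a summand $\K e$ as in Lemma \ref{lem:EP}. The character $[D_k]\mapsto\lambda_k$ takes the value $1$ on the idempotent $e$. Thus $(L,\rho)$ is adapted as soon as $[L]\neq0$ and $[D_k]\bullet[L]=\lambda_k[L]$ for $k=1,\dots,N$.

The torus $T$ bounds one disk of Maslov index $2$ through a given point for each $k$. It meets only $D_k$, once, and has boundary class $v_k$ \cite{CO}. So $(T,\rho_T)$ is adapted, by nonvanishing and the divisor axiom.

For $K$, put $\Sigma(D)=\sum_\beta n_\beta\rho_K(\beta)(D\cdot\beta)$. Lemma \ref{lem:disks} and the multinomial theorem give
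$$\Sigma(D_0)=\kappa\,,\qquad\Sigma(D_j)=\lambda_j\Big(\sum_i\frac{\lambda_i}\kappa\Big)^{d_j}=\lambda_j\,,\qquad\Sigma(D_i)=\sum_j\lambda_jd_j\frac{\lambda_i}\kappa=\lambda_i\,.$$
The winding numbers of $x_1,\dots,x_n,f-\epsilon$ span $H^1(K;\Q)$. The winding number of such a function along $\partial\beta$ is the intersection number of its divisor with $\beta$, and by \eqref{eq:div}, $\Sigma$ vanishes on these divisors. Hence $\sum_\beta n_\beta\rho_K(\beta)\partial\beta=0$, and $(K,\rho_K)$ is adapted as well. Its class $\xi$ is nonzero, because the disk meeting $D_0$ has weight $\kappa$, of positive valuation.

Set $c_s=c_s(e,\cdot)$. The first required property is continuity. The second follows from Lemma \ref{lem:control}, applied to $H$ and $\ol H$, together with Lemma \ref{lem:EP}. The third is Lemma \ref{lem:stab} for $(T,\rho_T)$.
\end{proof}

\subsection{The modular group}

We turn to the sphere, beginning with the algebra. Write $\Gamma=\mathrm{PSL}(2,\Z)=\langle\sigma\rangle*\langle\tau\rangle$, where $\sigma^2=\tau^3=1$, and put
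$$U=\sigma\tau=\begin{pmatrix}1&1\\0&1\end{pmatrix}\,,\qquad W=(\sigma\tau\sigma\tau\sigma\tau^{-1})^{12}\,.$$
Let $|g|$ be the least number of conjugates of $\sigma,\tau^{\pm1}$ whose product is $g$. This is a conjugation-invariant norm. By a \emph{letter} we mean an element, possibly trivial, of a specified free factor. The next lemma is a free product version of the description of such norms by cancellation in \cite{BGKM}.

\begin{lemma}\label{lem:cancel}
Any word representing $g$ can be turned into a word representing $1$ by changing at most $|g|$ of its letters, each within its factor.
\end{lemma}
\begin{proof}
Consider noncrossing partitions of the positions of a word, such that the letters of each block lie in one factor. Call a block bad if the product of its letters is nontrivial. A product of $|g|$ words of the form $c\,a\,c^{-1}$, with $a$ a letter, has such a partition with $|g|$ bad blocks.

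Two words representing $g$ are related by inserting or deleting trivial letters, splitting letters, and merging adjacent letters from the same factor. The first three moves clearly preserve the existence of a partition with at most $|g|$ bad blocks. Before a merge, unite the blocks of the two letters. This creates no crossing, as the letters are adjacent. It does not increase the number of bad blocks, as the factors are abelian.

So the given word has such a partition. Change one letter in each bad block to make its product trivial. A noncrossing partition always has a block of consecutive positions, and removing such blocks one at a time shows that the new word represents $1$.
\end{proof}

\begin{lemma}\label{lem:alg}
There is $C_1>0$ such that for all $m,k\in\Z$ and all integers $R,R'\geq0$,
$$\min\big(|m|,\max(R,R')\big)\leq C_1\big(1+|U^mW^{R'}U^kW^{-R}|\big)\,.$$
\end{lemma}
\begin{proof}
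List the signs of the exponents of $\tau^{\pm1}$ in the normal form of an element. Count the occurrences of $l$ consecutive pluses, and subtract the occurrences of $l$ consecutive minuses. This is a Brooks counting quasi-morphism \cite{Cal}. Let $q_l$ be its homogenization, and put $Q_1=q_3$, $Q_2=q_1-q_3$. Then
$$Q_1(U)=1\,,\quad Q_1(W)=0\,,\qquad Q_2(U)=0\,,\quad Q_2(W)=12\,.$$
Homogeneous quasi-morphisms vanish on torsion elements, so $|Q_1|$ and $|Q_2|$ are bounded by a constant times the norm.

Let $g=U^mW^{R'}U^kW^{-R}$ and $\nu=|g|+1$. Applying $Q_1$ and $Q_2$ to $g$ gives
\begin{equation}\label{eq:balance}
m+k=O(\nu)\,,\qquad R-R'=O(\nu)\,.
\end{equation}
Spell $g=g_1\cdots g_l$ by concatenating fixed words for $U^{\pm1}$ and $W^{\pm1}$. Change this word as in Lemma \ref{lem:cancel}, and let $p_0=1,p_1,\dots,p_l=1$ be the new partial products.

The edges of the Bass--Serre tree of $\Gamma$ are the elements of $\Gamma$, and edges $p,p'$ meet exactly when $p^{-1}p'$ is a letter. The four factors of $g$ thus give four subtrees, formed by the corresponding edges $p_\alpha$, and each subtree meets the next one cyclically. Two opposite subtrees must meet. Indeed, if the first and third are disjoint, then an edge separating them belongs to both the second and the fourth.

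Hence there are positions $\alpha\leq\beta$ in opposite factors such that $p_\alpha^{-1}p_\beta$ is a letter. Restoring the changed letters, we get $|g_{\alpha+1}\cdots g_\beta|\leq\nu$. Up to boundedly many letters at its ends, this subword has the form $U^aW^{R'}U^{a'}$ or $W^aU^kW^{a'}$. In the first case $Q_2$ gives $R'=O(\nu)$, and in the second $Q_1$ gives $k=O(\nu)$. The lemma now follows from \eqref{eq:balance}.
\end{proof}

\subsection{Link spectral invariants}

Fix four disjoint smooth closed disks of area $0.22$ in $S^2$:
$$B_1=\{r\leq0.22\}\,,\qquad B_2\subset\{0.24<r<0.48\}\,,\qquad B_3,B_4\subset\{r>\tfrac12\}\,.$$
For $q\in(0.21,0.22)$, let $\underline L^q$ be a link of four circles, one inside each $B_i$, each bounding a disk of area $q$ there. Put $\eta=(5q-1)/6>1/120$.

A link is $\eta$-monotone \cite{CHMSS} if $\mathrm{area}(X)+2\eta(k_X-1)$ is the same for all components $X$ of its complement, where $k_X$ is the number of boundary circles of $X$. This holds for $\underline L^q$. It also holds for the link of the four level circles $r=q,\,y,\,1-y,\,1-q$, where $y=(1+q)/3$.

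We use the following results of \cite[Theorem 1.13 and Section 7]{CHMSS}. An $\eta$-monotone link $\underline L\subset S^2$ with $k$ components has a spectral invariant $c_{\underline L}$ with these properties.
\begin{itemize}
\item \textbf{(continuity):} $c_{\underline L}(H)-c_{\underline L}(H')\leq\int_0^1\max(H_t-H'_t)\,dt$.
\item \textbf{(Lagrangian control):} if $H$ is constant on each component of $\underline L$, then $c_{\underline L}(H)$ is the average of these $k$ constants.
\item \textbf{(quasi-morphism):} on normalized Hamiltonians, $c_{\underline L}$ defines a quasi-morphism on $\widetilde{\Ham}(S^2)$. Its defect is bounded in terms of $k$, and its homogenization depends only on $k$ and $\eta$.
\end{itemize}
Write $c^q=c_{\underline L^q}$. Comparing the two links above, we find $C_2$, independent of $q$, such that
\begin{equation}\label{eq:levels}
\big|4c^q(h\circ r)-h(q)-h(y)-h(1-y)-h(1-q)\big|\leq C_2\qquad\text{for all }h\in C^\infty([0,1])\,.
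\end{equation}

Let $\mathbf p$ consist of one interior point of each $B_i$. Isotopy classes of essential simple closed curves in $S^2\setminus\mathbf p$ correspond to slopes in $\Q\cup\{\infty\}$, and the action on slopes gives a surjection $\Mod(S^2,\mathbf p)\to\Gamma$ \cite[Section 2.2]{FM}. We let $T$ have slope $\infty$, whose stabilizer is $\langle U\rangle$. Half twists map to conjugates of $U^{\pm1}$, and the Dehn twist about $T$ maps to $U^{\pm2}$.

Let $\Sym\underline L^q\subset\Sym^4S^2$ be the torus of configurations with one point on each circle. A \emph{chord} of $H$ is a path $x(t)=\phi^t_H(x(0))$ with both ends on this torus. Choose diffeomorphisms $g_0,g_1$, supported inside $\bigcup B_i$, with $g_0(\mathbf p)=x(0)$ and $g_1(\mathbf p)=x(1)$. Let $[x]\in\Gamma$ be the image of the mapping class of $g_1^{-1}\phi_Hg_0$. Equivalently, $[x]$ is the image of the braid obtained by joining the ends of $x$ to $\mathbf p$ inside the disks.

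The next lemma is proved by the argument of the Strip Lemma in \cite{PS26}. The difference is that we keep the spectral invariants in the estimate, instead of bounding them by the Hofer norm. The estimate is then useful even when $H^0$ and $H^1$ are far apart.

\begin{lemma}\label{lem:strip}
For any Hamiltonians $H^0,H^1$ on $S^2$, there are chords $x_0$ of $H^0$ and $x_1$ of $H^1$ with
$$\eta\,\big|[x_1]^{-1}[x_0]\big|\leq8\Big(\int_0^1\max(H^0_t-H^1_t)\,dt+c^q(H^1)-c^q(H^0)\Big)+1\,.$$
\end{lemma}
\begin{proof}
By compactness, every chord of a sufficiently small perturbation of $H^i$ is close to a chord of $H^i$, and so has the same class. We may therefore assume nondegeneracy, provided we prove the estimate with an arbitrarily small constant in place of $1$.

We recall the construction in \cite[Section 6]{CHMSS}. The Floer complex of $\Sym\underline L^q$ is generated by capped chords. The Hamiltonian on $\Sym^4S^2$ is the sum of $H^i$ over the four points. Near the diagonal $\Delta$ it is interpolated to the constant $4\int H^i_t\,\omega$, and there the almost complex structure is the standard one. The action $\cA^\eta$ is the usual action minus $\eta$ times the intersection number of the capping with $\Delta$. The number $4c^q(H^i)$ is the infimum of the action levels of the cycles representing the unit, and continuation maps preserve the unit.

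Given $\varepsilon>0$, there are regular continuation data from $H^1$ to $H^0$ such that every strip $u$ from $\hat x_1$ to $\hat x_0$ meets $\Delta$ only positively and satisfies
$$\cA^\eta(\hat x_0)\leq\cA^\eta(\hat x_1)+4\int_0^1\max(H^0_t-H^1_t)\,dt+\varepsilon-\eta\,(u\cdot\Delta)\,.$$
This is the usual energy estimate with the diagonal term retained, see \cite[Section 3]{PS26}.

Take a cycle representing the unit for $H^1$, of level at most $4c^q(H^1)+\varepsilon$. Its image contains a generator $\hat x_0$ of action at least $4c^q(H^0)$. Some strip $u$ joins a generator $\hat x_1$ of the original cycle to $\hat x_0$, and hence
$$\eta\,(u\cdot\Delta)\leq4\Big(\int_0^1\max(H^0_t-H^1_t)\,dt+c^q(H^1)-c^q(H^0)\Big)+2\varepsilon\,.$$
A small perturbation of $u$ meets $\Delta$ transversely at exactly $u\cdot\Delta$ smooth points. A meridian of $\Delta$ is a half twist, and along the boundary of $u$ the four points stay in their disks. So the braids of $x_0$ and $x_1$ differ by a product of $u\cdot\Delta$ conjugates of half twists or their inverses. Since $|U|\leq2$, we get $|[x_1]^{-1}[x_0]|\leq2(u\cdot\Delta)$.
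\end{proof}

\subsection{Proof of Proposition \ref{prop:sphere}}

The idea is to bound $h\circ r$ from above by a Hamiltonian generating a high power of a Dehn twist, and to choose $q$ so that the two have nearly the same spectral invariant.

\begin{proof}[Proof of Proposition \ref{prop:sphere}]
Being a twelfth power, $W$ is the image of a mapping class which fixes each point of $\mathbf p$. Represent this class by a diffeomorphism $w$ which is the identity near $\bigcup B_i$. By Moser's argument we may take $w$ to preserve area, and then $w\in\Ham(S^2)$. The curve $w^R(T)$ avoids the disks $B_i$ and has slope $W^R\infty$.

Put $y_0=1.21/3$ and $I=(y_0,y_0+\delta)$, where $\delta=\min\big(1/300,\,1/(960C_1)\big)$. Choose a smooth function $g\geq0$ on $[0,1]$, supported in $[0.23,0.49]$, with $g(y)=1+y-y_0$ on $[0.24,0.48]$. Then $1\leq g\leq1+\delta$ on $I$.

The map $\phi_{g\circ r}$ is the identity outside the annuli $0.23\leq r\leq0.24$ and $0.48\leq r\leq0.49$, and it performs one Dehn twist in each of them. The first twist is trivial in $\Mod(S^2,\mathbf p)$, and the second annulus is parallel to $T$. So, for $m\in\Z$, every chord of $m\,g\circ r$ has class $U^{\pm2m}$.

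Now let $h,R,R',F$ be as in the proposition, with $t=\max h>0$, and put $d=\int_0^1\osc(F_\varsigma-h\circ r)\,d\varsigma$. Choose $y\in I$ with $h(y)=t$, and set
$$q=3y-1\in(0.21,0.22)\,,\qquad m=\lceil t\rceil\,,\qquad G=m\,g\circ r\,.$$
Then $G\geq h\circ r$. Both $g$ and $h$ vanish at $q$, $1-y$ and $1-q$, so \eqref{eq:levels} gives
$$4\big(c^q(G)-c^q(h\circ r)\big)\leq mg(y)-t+2C_2\leq m\delta+1+2C_2\,.$$
By the inequality $G\geq h\circ r$ and by continuity,
$$\int_0^1\max(F_\varsigma-G)\,d\varsigma+c^q(h\circ r)-c^q(F)\leq d\,.$$

Since $\phi_F$ maps $w^R(T)$ to $w^{R'}(T)$, and these curves avoid the disks, the class of any chord of $F$ maps $W^R\infty$ to $W^{R'}\infty$. It is thus of the form $W^{R'}U^kW^{-R}$. Apply Lemma \ref{lem:strip} with $H^0=F$ and $H^1=G$, and then Lemma \ref{lem:alg}. We obtain
$$\tfrac12t\leq\min\big(2m,\max(R,R')\big)\leq C_1\big(1+120\,(8d+2m\delta+4C_2+3)\big)\,.$$
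By the choice of $\delta$, the term $240C_1m\delta$ is at most $(t+1)/4$. Absorbing it into the left-hand side gives $t\leq C(1+d)$, with $C$ independent of $h,R,R',F$.
\end{proof}

\begin{thebibliography}{CHMSS22}\small

\bibitem[Alb05]{Alb05} P.~Albers. On the extrinsic topology of Lagrangian submanifolds. \emph{Int. Math. Res. Not.}, 2005. Erratum, 2010.

\bibitem[Alb08]{Alb08} P.~Albers. A Lagrangian Piunikhin--Salamon--Schwarz morphism and two comparison homomorphisms in Floer homology. \emph{Int. Math. Res. Not.}, 2008.

\bibitem[Aur07]{Aur} D.~Auroux. Mirror symmetry and $T$-duality in the complement of an anticanonical divisor. \emph{J. G\"okova Geom. Topol.} 1, 2007.

\bibitem[BC07]{BC07} P.~Biran and O.~Cornea. Quantum structures for Lagrangian submanifolds. arXiv:0708.4221.

\bibitem[BC12]{BC12} P.~Biran and O.~Cornea. Lagrangian topology and enumerative geometry. \emph{Geom. Topol.} 16, 2012.

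\bibitem[BGKM16]{BGKM} M.~Brandenbursky, \'S.~Gal, J.~K\c edra, and M.~Marcinkowski. The cancellation norm and the geometry of bi-invariant word metrics. \emph{Glasg. Math. J.} 58, 2016.

\bibitem[Bre20]{Bre} J.~Brendel. Real Lagrangian tori and versal deformations. arXiv:2002.03696.

\bibitem[Cal09]{Cal} D.~Calegari. \emph{scl}. MSJ Memoirs 20, 2009.

\bibitem[Che00]{Che} Yu.~Chekanov. Invariant Finsler metrics on the space of Lagrangian embeddings. \emph{Math. Z.} 234, 2000.

\bibitem[CS10]{CS} Yu.~Chekanov and F.~Schlenk. Notes on monotone Lagrangian twist tori. \emph{Electron. Res. Announc. Math. Sci.} 17, 2010.

\bibitem[Cho04]{Cho} C.-H.~Cho. Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus. \emph{Int. Math. Res. Not.}, 2004.

\bibitem[CO06]{CO} C.-H.~Cho and Y.-G.~Oh. Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds. \emph{Asian J. Math.} 10, 2006.

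\bibitem[CHMSS22]{CHMSS} D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini, and I.~Smith. Quantitative Heegaard Floer cohomology and the Calabi invariant. \emph{Forum Math. Pi} 10, 2022.

\bibitem[EP03]{EP} M.~Entov and L.~Polterovich. Calabi quasimorphism and quantum homology. \emph{Int. Math. Res. Not.}, 2003.

\bibitem[FM12]{FM} B.~Farb and D.~Margalit. \emph{A primer on mapping class groups}. Princeton University Press, 2012.

\bibitem[Fuk10]{Fuk} K.~Fukaya. Cyclic symmetry and adic convergence in Lagrangian Floer theory. \emph{Kyoto J. Math.} 50, 2010.

\bibitem[FOOO12]{FOOO12} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono. Toric degeneration and non-displaceable Lagrangian tori in $S^2\times S^2$. \emph{Int. Math. Res. Not.}, 2012.

\bibitem[FOOO19]{FOOO19} K.~Fukaya, Y.-G.~Oh, H.~Ohta, and K.~Ono. Spectral invariants with bulk, quasi-morphisms and Lagrangian Floer theory. \emph{Mem. Amer. Math. Soc.} 260, 2019.

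\bibitem[Hof90]{Hof} H.~Hofer. On the topological properties of symplectic maps. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115, 1990.

\bibitem[Ing52]{Ing} A.~W.~Ingleton. The Hahn--Banach theorem for non-Archimedean valued fields. \emph{Proc. Cambridge Philos. Soc.} 48, 1952.

\bibitem[JK26]{JK} H.~Jo and J.~Kang. Biran decomposition and relative symplectic cohomology. arXiv:2610.01334.

\bibitem[KS23]{KS} Y.~Kawamoto and E.~Shelukhin. Spectral invariants over the integers. arXiv:2310.19033.

\bibitem[Kha09]{Kha} M.~Khanevsky. Hofer's metric on the space of diameters. \emph{J. Topol. Anal.} 1, 2009.

\bibitem[LZ18]{LZ} R.~Leclercq and F.~Zapolsky. Spectral invariants for monotone Lagrangians. \emph{J. Topol. Anal.} 10, 2018.

\bibitem[MS12]{MS} D.~McDuff and D.~Salamon. \emph{$J$-holomorphic curves and symplectic topology}. Second edition, AMS, 2012.

\bibitem[OT09]{OT} Y.~Ostrover and I.~Tyomkin. On the quantum homology algebra of toric Fano manifolds. \emph{Selecta Math.} 15, 2009.

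\bibitem[PT20]{PT} J.~Pascaleff and D.~Tonkonog. The wall-crossing formula and Lagrangian mutations. \emph{Adv. Math.} 361, 2020.

\bibitem[PS23]{PS23} L.~Polterovich and E.~Shelukhin. Lagrangian configurations and Hamiltonian maps. \emph{Compos. Math.} 159, 2023.

\bibitem[PS26]{PS26} L.~Polterovich and E.~Shelukhin. The space of equators has infinite Hofer's diameter. arXiv:2610.31940.

\bibitem[ST25]{ST} B.~Serraille and I.~Trifa. On link quasimorphisms on the sphere and the equator conjecture. arXiv:2509.14996.

\bibitem[Sey13]{Sey} S.~Seyfaddini. Unboundedness of the Lagrangian Hofer distance in the Euclidean ball. arXiv:1310.1057.

\bibitem[Ush13]{Ush} M.~Usher. Hofer's metrics and boundary depth. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.

\bibitem[Zap15]{Zap15} F.~Zapolsky. The Lagrangian Floer-quantum-PSS package and canonical orientations in Floer theory. arXiv:1505.02253.

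\bibitem[Zap25]{Zap25} F.~Zapolsky. On the Lagrangian Hofer geometry of Clifford tori. arXiv:2508.02501.

\end{thebibliography}

\end{document}
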